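\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The first moment of Sali\'e sums in almost all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the asymptotic formula for the first moment of Sali\'e sums holds, with a power saving, in almost all intervals of moduli of length $X^\eps$, for every $\eps>0$. The Linnik--Selberg conjecture would only reach intervals of length $X^{1/2+\eps}$. Thus the bias found by Louvel is present in almost every very short interval. When the product of the two parameters is not a square, we also obtain a Chowla-type estimate for Sali\'e sums on average over $X^\eps$ shifts. The proof uses no automorphic forms. It covers the pairs of quadratic roots with nearby moduli by lattice lines along which both phases have a period free of large prime factors.
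\end{abstract}
\maketitle

\section{Introduction}

Let $m,n$ be non-zero integers and write $e(z)=\exp(2\pi iz)$. The Sali\'e sum to an odd modulus $c\ge1$ is
\[
K_2(m,n;c)=\sum_{x\bar x\equiv1\ (\mathrm{mod}\ c)}\Big(\frac xc\Big)\,e\Big(\frac{mx+n\bar x}{c}\Big).
\]
Put $\epsilon_c=1$ or $i$ according as $c\equiv1$ or $3$ modulo $4$. For $(c,2n)=1$, Sali\'e's evaluation \cite[Lemma 12.4]{IK} reads
\begin{equation}\label{salie}
K_2(m,n;c)=\epsilon_c\sqrt c\,\Big(\frac nc\Big)\sum_{\nu^2\equiv mn\ (\mathrm{mod}\ c)}e\Big(\frac{2\nu}{c}\Big).
\end{equation}
Through this formula, the distribution of the sums over prime moduli was determined by Duke, Friedlander and Iwaniec \cite{DFI} and by T\'oth \cite{To}.

Here $c$ runs over the integers. Fix a periodic function $\psi:\Z\to\C$ vanishing at even integers, and set
\[
\cK(c)=\psi(c)\,\overline{\epsilon_c}\,\frac{K_2(m,n;c)}{\sqrt c}.
\]
The individual bound $K_2(m,n;c)\ll(m,n,c)^{1/2}\tau(c)\sqrt c$ gives $\cK(c)\ll\tau(c)$. When $\psi$ is an even Dirichlet character restricted to the odd multiples of a fixed integer, Louvel \cite{Lo} used the Kuznetsov formula of weight $1/2$ to prove
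\begin{equation}\label{louvel}
\sum_{c\le X}\cK(c)=CX+O(X^{3/4+\eps}).
\end{equation}
He also computed $C$, which can be non-zero when $mn$ is a square. In that case the sums are biased.

We ask how many consecutive moduli are needed to see this mean value. Formula \eqref{louvel} applies to intervals of length $X^{3/4+\eps}$. For closely related sums, spectral theory gives Kuznetsov's exponent $2/3$ in place of $3/4$; see \cite{Ku,By,He,AD}. The Linnik--Selberg conjecture predicts the exponent $1/2$. This is a natural limit, since a single tempered Maa\ss{} form contributes a term of size $X^{1/2}$. Estimates for the error term, pointwise or in mean square, therefore say nothing about shorter intervals. For multiplicative functions, the theorem of Matom\"aki and Radziwi\l\l{} \cite{MR} reaches almost all very short intervals, but $\cK$ is only twisted multiplicative and its Dirichlet series has no Euler product. Our main result is that, for almost all intervals, any power of $X$ is long enough.

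\begin{thm}\label{main}
There is a constant $C=C(\psi,m,n)$, which vanishes unless $mn$ is a square, with the following property. For every $\eps>0$ there is $\delta=\delta(\eps)>0$ such that, for $X^\eps\le Y\le X$,
\[
\frac1X\int_X^{2X}\Big|\sum_{x<c\le x+Y}\cK(c)-CY\Big|^2dx\ll Y^2X^{-\delta}.
\]
If $mn$ is not a square, the same bound holds for $\cK(c)e(\theta c)$, with $C=0$, uniformly in $\theta\in\R$.
\end{thm}

The constant $C$ is necessarily the mean value of $\cK$, so it is the constant in \eqref{louvel} whenever that formula applies.

Theorem \ref{main} bears on two other problems. El Abdalaoui, Shparlinski and Steiner \cite{ESS} proposed an analogue of Chowla's conjecture for Kloosterman sums as the modulus varies. For Sali\'e sums we obtain cancellation in the correlations after a short average over the shifts, as Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT1} did for the Liouville function, and we save a power of $X$.

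\begin{cor}\label{chowla}
Assume that $mn$ is not a square, and let $\eps>0$. There is $\delta>0$ such that, for $X^\eps\le Y\le X$ and every function $b$ with $|b|\le1$,
\[
\sum_{1\le\ell\le Y}\Big|\sum_{X<c\le2X}\cK(c)\,b(c+\ell)\Big|\ll YX^{1-\delta}.
\]
Moreover, for every fixed $r\ge1$,
\[
\sum_{1\le\ell_1,\dots,\ell_r\le Y}\Big|\sum_{X<c\le2X}\cK(c)\cK(c+\ell_1)\cdots\cK(c+\ell_r)\Big|\ll Y^rX^{1-\delta}.
\]
\end{cor}

For instance, Sali\'e sums cancel with a power saving along the shifted primes $p-\ell$, for almost all $\ell\le X^\eps$.

The second problem is the distribution of the roots of $\nu^2\equiv d\pmod c$. Fix $d\ne0$. Given $q\ge1$, $h\neq0$ and $\omega:(\Z/q\Z)^2\to\C$ with $|\omega|\le1$, put
\[
W(c)=\frac1q\sum_{\substack{\nu\ (\mathrm{mod}\ qc)\\ \nu^2\equiv d\ (\mathrm{mod}\ c)}}\omega(c,\nu)\,e\Big(\frac{h\nu}{qc}\Big).
\]
For $q=1$ these are the Weyl sums studied by Hooley \cite{Ho1} and, for square $d$, by Dartyge and Martin \cite{DM}. We deduce Theorem \ref{main} from the following statement.

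\begin{thm}\label{weyl}
There are constants $\mathfrak c=\mathfrak c(d,q,h,\omega)\ll(q|h|)^{o(1)}$, which vanish unless $d$ is a square, with the following property. For every $\eps>0$ there is $\delta=\delta(\eps)>0$ such that, for $X^\eps\le Y\le X$ and $q,|h|\le X^\delta$,
\[
\frac1X\int_X^{2X}\Big|\sum_{x<c\le x+Y}W(c)-\mathfrak cY\Big|^2dx\ll Y^2X^{-\delta}.
\]
If $d$ is not a square, the same bound holds for $W(c)e(\theta c)$, uniformly in $\theta\in\R$.
\end{thm}

Let $\mathcal N(x,Y;I)$ count the pairs $(c,\nu)$ with $x<c\le x+Y$, $\nu^2\equiv d\pmod c$ and $\nu/c\in I$.

\begin{cor}\label{equi}
Assume that $d$ is not a square, and let $\eps>0$. There is $\delta>0$ such that, for $X^\eps\le Y\le X$ and all $x\in[X,2X]$ outside a set of measure $O(X^{1-\delta})$,
\[
\mathcal N(x,Y;I)=|I|\,\mathcal N\big(x,Y;[0,1)\big)+O(YX^{-\delta})
\]
for every interval $I\subset[0,1)$.
\end{cor}

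By comparison, Hooley's method of bounding $|W(c)|$ on average \cite{Ho2} saves only a small power of $\log X$.

We now outline the proof. By the classical correspondence of Gauss, a root modulo $c$ is a primitive vector $v$ with $Q(v)=c$, for one of finitely many binary forms $Q$. Along a lattice line $\det(v,u)=D$, the phase attached to $v$ is essentially a Kloosterman fraction modulo $D$. If $D$ is friable, that is, free of large prime factors, then the $q$-analogue of van der Corput's method \cite{HB1,GR} gives cancellation on very short segments. Heath-Brown \cite{HB2} used this mechanism for the roots of a cubic congruence.

A short interval of moduli contains no long segments in general. After squaring, however, we sum over pairs $v,v'$ with $|Q(v)-Q(v')|\le Y$, and this condition is \emph{linear} in $v$ once $z=v+v'$ is fixed. It defines a thin strip containing about $Y$ lattice points, which we may cut into lines in many directions $u$. The two moduli on such a line are $D$ and $\det(z,u)-D$. We keep only the lines on which both are friable, and show by a variance estimate that these lines cover the strip evenly. This step is in the spirit of Jutila's circle method \cite{Ju}.

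It remains to write almost every integer as a sum of two almost equal friable integers, in the expected number of ways. This follows from a Fourier uniformity estimate in short intervals (Theorem \ref{fourier}). The method for that estimate is not new. It comes from Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT2} and Walsh \cite{Wa}, and was developed with polynomial bounds in \cite{MRSTT}. We include a full proof for the weight that we need.

\begin{rem}
The exponent $\delta$ is effective but very small, and we have not tried to optimize it. We prove nothing for an individual shift in Corollary \ref{chowla}. The argument depends on \eqref{salie}, so it does not apply to classical Kloosterman sums.
\end{rem}

Section \ref{sec:ex} illustrates how the proof produces the constant $C$.

\medskip
\noindent{\it Notations.} We write $\tau$ for the divisor function, $\|\alpha\|$ for the distance from $\alpha$ to $\Z$, and $(a,b^\infty)$ for the largest divisor of $a$ composed of primes dividing $b$. An expression $e(a\bar s/r)$ is zero when $(s,r)>1$. Implied constants may depend on $m,n,\psi,d,\eps$ and on the integer $k$ introduced in Section \ref{sec:friable}, but not on $q,h,\omega,\theta$. The numbers $\eta_0,\dots,\eta_4$ lie in $(0,1)$ and depend only on $k$.

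\section{Quadratic roots along lattice lines}\label{sec:lines}

Consider the forms $Q(x,y)=ax^2+2bxy+a'y^2$ with integers $a,b,a'$ and $b^2-aa'=d$, omitting the negative definite ones. They fall into finitely many $SL_2(\Z)$-classes, and we fix one form in each class. Let $B$ be the symmetric bilinear form with $B(v,v)=Q(v)$. It is integral, and
\begin{equation}\label{gram}
B(v,u)^2-d\det(v,u)^2=Q(v)Q(u).
\end{equation}

The stabilizer of $Q$ in $SL_2(\Z)$ acts freely on $\{v\in\R^2:Q(v)>0\}$, and has a convex angular sector $\cD$ as a fundamental domain. If $d$ is not a square, then $Q(v)\asymp|v|^2$ on $\cD$. If $d$ is a square, the stabilizer is $\{\pm1\}$. In that case there are primitive vectors $u_1,u_2\in\Z^2$ such that $Q(v)$ is a positive constant times $\det(v,u_1)\det(v,u_2)$, and we take
\[
\cD=\{v:\det(v,u_1)>0,\ \det(v,u_2)>0\}.
\]

For $v\in\Z^2$ with $Q(v)>0$, define
\[
\Phi(v)=\frac1q\sum_{v'}\omega\big(Q(v),B(v,v')\big)\,e\Big(\frac{hB(v,v')}{qQ(v)}\Big),
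\]
where $v'\in\Z^2$ runs modulo $qv$ over the solutions of $\det(v,v')=1$. Thus $|\Phi|\le1$, and $\Phi(v)=0$ unless $v$ is primitive.

A pair $(c,\nu)$ with $\nu^2\equiv d\pmod c$ determines a form with coefficients $c$, $2\nu$ and $(\nu^2-d)/c$. This form equals $Q(xv+yv')$ for exactly one of our $Q$, and for a basis with $\det(v,v')=1$ that is unique if $v\in\cD$. Here $c=Q(v)$ and $\nu=B(v,v')$. Hence
\begin{equation}\label{gauss}
W(c)=\sum_Q\ \sum_{v\in\cD\cap\Z^2,\ Q(v)=c}\Phi(v).
\end{equation}
There are $O(\tau(c))$ roots modulo $c$. Summing over the square divisors of $c$, we also get
\begin{equation}\label{reps}
\#\{v\in\cD\cap\Z^2:Q(v)=c\}\ll c^{o(1)}.
\end{equation}

\begin{lem}\label{line}
Let $u,u^*\in\Z^2$ satisfy $\det(u,u^*)=1$, and let $D\ge1$. The lattice points with $\det(v,u)=D$ are the vectors $v=su-Du^*$ with $s\in\Z$. There is a function $\Phi_D$ of period $qD$ such that, whenever $Q(v)>0$,
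\[
\Phi(v)=\Phi_D(s)+O\Big(\frac{|hB(v,u)|}{D\,Q(v)}\Big).
\]
If $D=D_0D_1$ with $(D_1,qD_0)=1$, then
\[
\Phi_D(s)=F(s)\,e\Big(-\frac{h\,\overline{qD_0s}}{D_1}\Big),
\]
where $F$ has period $qD_0$ and $|F|\le1$.
\end{lem}

\begin{proof}
Write $v'=s'u+ju^*$. The condition $\det(v,v')=1$ reads $sj+Ds'=1$, and it implies $u=jv+Dv'$. Pairing with $v$ gives
\[
\frac{B(v,v')}{Q(v)}=-\frac jD+\frac{B(v,u)}{D\,Q(v)}.
\]
As $v'$ runs modulo $qv$, the integer $j$ runs modulo $qD$ over the solutions of $sj\equiv1\pmod D$. We may therefore take
\[
\Phi_D(s)=\frac1q\sum_{j}\omega\big(Q(v),B(v,v')\big)\,e\Big(-\frac{hj}{qD}\Big).
\]
The value of $\omega$ depends only on $s,s',j$ modulo $q$. Since $D_1s'=(1-sj)/D_0$, it depends only on $s$ and $j$ modulo $qD_0$. The Chinese remainder theorem now gives the factorization, and the case $D_1=1$ gives the period.
\end{proof}

The next lemma is a standard form of the $q$-van der Corput method.

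\begin{lem}\label{vdc}
Fix $j\ge1$. Let $p\asymp P$ be a prime not dividing $a$. For $1\le i\le j$, let $F_i$ be bounded by $1$ and have a period $q_i\ll P$ coprime to $p$. Then, for every real $\theta$ and every interval $I$ of length $O(P^2)$,
\[
\sum_{s\in I}e\Big(\frac{a\bar s}{p}+\theta s\Big)F_1(s)\cdots F_j(s)\ll_jP^{2-2^{-j-1}}.
\]
\end{lem}

\begin{proof}
If $f$ is supported on $I$, then Cauchy's inequality over the classes modulo $q_1$ gives
\[
\Big|\sum_sF_1(s)f(s)\Big|^2\le q_1\sum_{|t|\ll P^2/q_1}\Big|\sum_sf(s+tq_1)\overline{f(s)}\Big|.
\]
We apply this with $q_1,\dots,q_j$ in turn, which removes all the $F_i$ and the linear phase. Let $\Sigma$ be the sum in the lemma. We find that $|\Sigma/P^2|^{2^j}$ is at most a constant times the average, over $|t_i|\ll P^2/q_i$, of
\[
P^{-2}\Big|\sum_{s\in I'}e\Big(\frac ap\sum_{A\subset\{1,\dots,j\}}(-1)^{|A|}\,\overline{s+t_A}\Big)\Big|,\qquad t_A=\sum_{i\in A}t_iq_i.
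\]
Here $I'\subset I$ is an interval depending on the $t_i$, and poles are omitted. Apart from a proportion $O(1/P)$ of the tuples, $p\nmid t_A$ for all non-empty $A$. The rational function then has a simple pole at $0$, so Weil's theorem bounds each complete sum modulo $p$ by $O(\sqrt p)$. The average is therefore $O(P^{-1/2})$.
\end{proof}

\section{Friable integers in short intervals}\label{sec:friable}

Fix an integer $k\ge20$, let $P$ be large, and put
\[
N=P^{k+1/2},\qquad J=P^{10},\qquad T=N/J,\qquad V_x=(x,xe^{1/T}].
\]
For $x\asymp N$, the interval $V_x$ has length $\asymp J$. In this section $m$ and $n$ are summation variables, and sets of positive reals are measured with $dx/x$.

For $1\le i\le k$, let $\cP_i$ be the set of primes in $(2^{i-1}P,2^iP]$. Let $\mathcal M$ be the set of products $p_1\cdots p_k$ with $p_i\in\cP_i$, and define
\[
g(n)=\frac1\sigma\,\#\{m\in\mathcal M:m\mid n\},\qquad\sigma=\sum_{m\in\mathcal M}\frac1m\asymp(\log P)^{-k}.
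\]
For $n\ll N$ we have $g(n)\ll(\log P)^k$. If $n\asymp N$ and $g(n)\ne0$, then
\begin{equation}\label{shape}
n=l\,p_1\cdots p_k,\qquad l\asymp\sqrt P,\quad p_i\in\cP_i.
\end{equation}

\begin{lem}\label{major}
There is $\eta_1$ such that, for $|t|\le N^3$, $1\le r\le P^{\eta_1}$ and $a\in\Z$,
\[
\int_{x\asymp N}\ \sup_{I\subset V_x}\Big|\sum_{\substack{n\in I\\ n\equiv a\ (\mathrm{mod}\ r)}}g(n)n^{it}-\frac1r\int_Iy^{it}\,dy\Big|\,\frac{dx}x\ll JP^{-\eta_1},
\]
where $I$ runs over intervals.
\end{lem}

\begin{proof}
Put $S=TP$. Let $\phi\ge0$ be smooth, supported in $[-1,1]$ and of integral $1$, and set
\[
\mathcal E(x)=\sum_{n\equiv a\ (\mathrm{mod}\ r)}g(n)n^{it}\phi\Big(S\log\frac nx\Big)-\frac1r\int_0^\infty y^{it}\phi\Big(S\log\frac yx\Big)dy.
\]
The integral $S\int_I\phi(S\log(y/x))\,dx/x$ equals $1_I(y)$ unless $y$ is within $O(J/P)$ of an endpoint of $I$. So the left side in the lemma is
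\begin{equation}\label{smoothing}
\ll P\int_{x\asymp N}|\mathcal E(x)|\,\frac{dx}x+JP^{-1+o(1)}.
\end{equation}

Write $n=ml$ and $y=ml$ with $m\in\mathcal M$. All relevant $l$ lie in a fixed interval $\mathcal L$ with endpoints $\asymp\sqrt P$. By Fourier inversion, with a rapidly decaying function $\widehat\phi$,
\[
\mathcal E(x)=\frac1{\sigma S}\sum_{\substack{b\ (\mathrm{mod}\ r)\\(b,r)=1}}\int_\R\widehat\phi\Big(\frac\xi S\Big)M_b(t+\xi)L_b(t+\xi)\,x^{-i\xi}\,d\xi,
\]
where
\[
M_b(\xi)=\sum_{\substack{m\in\mathcal M\\ m\equiv b\ (\mathrm{mod}\ r)}}m^{i\xi},\qquad
L_b(\xi)=\sum_{\substack{l\in\mathcal L\\ bl\equiv a\ (\mathrm{mod}\ r)}}l^{i\xi}-\frac1r\int_{\mathcal L}l^{i\xi}\,dl.
\]

We claim that $L_b(\xi)\ll P^{1/2-\eta_0}$ for $|\xi|\le2N^3$ and $r\le P^{1/10}$. For $|\xi|\le P^{1/4}$, Euler summation gives the bound $O(1+|\xi|)$. For larger $|\xi|$, the integral is $O(P^{1/4})$. For the sum we use van der Corput's estimate \cite[Theorems 5.9 and 5.13]{Ti}: if $j\ge2$ and $|f^{(j)}|\asymp\lambda$ on an interval of length $\asymp L$, then
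\[
\sum e(f)\ll L\lambda^{1/(2^j-2)}+L^{1-2^{2-j}}\lambda^{-1/(2^j-2)}.
\]
In our case $L=\sqrt P/r$ and $\lambda=|\xi|L^{-j}$. As $|\xi|\ge L^{1/2}$, there is a bounded $j\ge2$ with $L^{-3/2}\le\lambda\le L^{-1/2}$. Both terms then save a power of $L$, which proves the claim.

The range $|\xi|>N^3$ in the formula for $\mathcal E(x)$ is negligible. Since $S\le P^k$, Plancherel's formula and the mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} give
\[
\Big(\int_{x\asymp N}|\mathcal E(x)|^2\,\frac{dx}x\Big)^{1/2}\ll\frac{rP^{1/2-\eta_0}P^k}{\sigma S}=rJP^{-1-\eta_0+o(1)}.
\]
By \eqref{smoothing}, the lemma holds with $\eta_1=\min(\eta_0/3,1/10)$.
\end{proof}

\begin{thm}\label{fourier}
There is $\eta_2$ such that
\[
\int_{x\asymp N}\ \sup_{\alpha\in\R}\Big|\sum_{n\in V_x}(g(n)-1)e(\alpha n)\Big|\,\frac{dx}x\ll JP^{-\eta_2}.
\]
\end{thm}

\begin{proof}
Let $\beta=P^{-\eta}$, where $\eta>0$ is small in terms of $k$. The exponents written $O(1)$ below do not depend on $\eta$. It suffices to derive a contradiction, for large $P$, from the assumption that the supremum exceeds $\beta J$ on a set of measure at least $\beta$.

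By Lemma \ref{major} with $t=0$ and $r=1$, all partial sums of $g-1$ in $V_x$ are $O(\beta^4J)$, outside a set of measure $\beta^2$. For the remaining $x$, partial summation shows that a frequency $\alpha$ giving a sum larger than $\beta J$ has $\|\alpha\|>\beta^{-2}/J$. The term $-1$ then contributes at most $\beta^2J$.

Cut the positive reals into intervals of measure $\beta^2/T$, which we call blocks. Moving $x$ within a block changes the sum by $O(\beta^2J(\log P)^k)$. We obtain a union $S_0$ of blocks, of measure $\gg\beta$, and a function $\alpha_0:S_0\to\R/\Z$, constant on each block, such that
\begin{equation}\label{large}
\Big|\sum_{n\in V_x}g(n)e(\alpha_0(x)n)\Big|\gg\beta J,\qquad\|\alpha_0(x)\|>\frac{\beta^{-2}}J\qquad(x\in S_0).
\end{equation}

Write $\cP=\cP_1$ and $\rho_j=P^{-j}/J$. Let $S_j$ be a finite union of intervals of numbers $\asymp NP^j$, and let $\alpha_j:S_j\to\R/\Z$ be a step function. We call $\alpha_j$ \emph{coherent} if
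\[
\int\#\Big\{(p,p')\in\cP^2:\
\begin{matrix}py,\ p'y\in S_j,\\ \|p\alpha_j(py)-p'\alpha_j(p'y)\|\ll P\rho_j\end{matrix}\Big\}\,\frac{dy}y\ \ge\ \beta^{O(1)}|\cP|^2.
\]

We first check that $\alpha_0$ is coherent. We have $g(n)=\sigma_1^{-1}\sum_{p\in\cP,\,p\mid n}g_1(n/p)$, where $\sigma_1=\sum_{p\in\cP}1/p$ and $g_1$ is defined like $g$ from $\cP_2,\dots,\cP_k$. By \eqref{large}, for each $x\in S_0$ there are at least $\beta^2|\cP|$ primes $p\in\cP$ such that
\begin{equation}\label{down}
\Big|\sum_{n\in V_y}g_1(n)e(\alpha n)\Big|\ge\beta^2J/P
\end{equation}
holds with $y=x/p$ and $\alpha=p\alpha_0(x)$. For fixed $y$, the large sieve shows that the frequencies satisfying \eqref{down} are covered by $\beta^{-5}$ arcs of length $2P/J$. Coherence follows from Cauchy's inequality over $y$ and these arcs.

We now pass to larger scales, following Walsh \cite{Wa}.

\begin{lem}\label{lift}
Let $0\le j<k$ and let $\alpha_j$ be coherent. There is a coherent $\alpha_{j+1}$ such that, for every $z\in S_{j+1}$, at least $\beta^{O(1)}|\cP|$ primes $p\in\cP$ satisfy
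\begin{equation}\label{link}
z/p\in S_j,\qquad\|p\alpha_{j+1}(z)-\alpha_j(z/p)\|\ll\rho_j.
\end{equation}
\end{lem}

\begin{proof}
For $z\asymp NP^{j+1}$, consider the primes $p\in\cP$ with $z/p\in S_j$, and write $a_p=\alpha_j(z/p)$. Join two distinct such primes if $\|p'a_p-pa_{p'}\|\ll P\rho_j$. Substitute $z=pp'y$ in the definition of coherence. This shows that the graph has $\beta^{O(1)}|\cP|^2$ edges or more for all $z$ in a set $S_{j+1}$ of measure at least $\beta^{O(1)}$.

To each edge $\{p,p'\}$ we attach $\gamma\in\R/\Z$ with
\[
\|p\gamma-a_p\|+\|p'\gamma-a_{p'}\|\ll\rho_j.
\]
Indeed, if $p\gamma=a_p$, then $p'\gamma-a_{p'}$ is within $O(\rho_j)$ of a multiple of $1/p$. We remove that multiple by adding a suitable multiple of $1/p$ to $\gamma$.

The values attached to two edges meeting at $p$ differ by $b/p+O(\rho_j/P)$, with $b\in\Z$. Around a cycle on four distinct primes, we get $\|\sum_{i\le4}b_i/p_i\|\ll P^{-11}$. This forces $p_i\mid b_i$ for each $i$. Hence the four values agree up to $O(\rho_j/P)$.

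By Cauchy's inequality, the graph has at least $\beta^{O(1)}|\cP|^4$ such cycles. So some edge lies on at least $\beta^{O(1)}|\cP|^2$ of them, and these cycles pass through at least $\beta^{O(1)}|\cP|$ vertices. Let $\alpha_{j+1}(z)$ be the value attached to that edge. Then \eqref{link} holds at all these vertices. Only finitely many configurations occur, so $\alpha_{j+1}$ can be chosen to be a step function.

Finally, put $y=z/p$ in \eqref{link} and apply Cauchy's inequality in $y$. Two primes $p,p'$ that satisfy \eqref{link} with the same $y$ have
\[
\|p\alpha_{j+1}(py)-p'\alpha_{j+1}(p'y)\|\ll\rho_j=P\rho_{j+1}.
\]
Thus $\alpha_{j+1}$ is coherent.
\end{proof}

Apply Lemma \ref{lift} $k-8$ times. Choose one point $z\in S_{k-8}$, and put $\gamma=\alpha_{k-8}(z)$ and $M=P^{k-8}=TP^{3/2}$. Descending by \eqref{link}, we find a set $\mathcal A$ of at least $\beta_1M$ integers $m\asymp M$, with $\beta_1=\beta^{O(1)}$, such that
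\begin{equation}\label{top}
z/m\in S_0,\qquad\|m\gamma-\alpha_0(z/m)\|\ll1/J.
\end{equation}

The integers $m$ for which $z/m$ lies in a given block form an interval of length $\asymp M_0=\beta^2P^{3/2}$. So the blocks met by $z/\mathcal A$ have total measure $\gg\beta_1$, and one of them accounts for $\gg\beta_1M_0$ elements of $\mathcal A$. Since $\alpha_0$ is constant on that block, every difference $s$ of two such elements has $\|s\gamma\|\ll1/J$. Among these differences there are an $r$ with $1\le r\ll1/\beta_1$ and an $s$ with $\beta_1M_0\ll s\ll M_0$.

The first gives $\gamma=a/r+\xi$ with $\xi\ll1/J$. As $s\xi=o(1/r)$, the second gives $r\mid sa$ and $\xi\ll(\beta_1M_0J)^{-1}$. Put $t=2\pi\xi z$, so that $|t|\le\beta^{-O(1)}T^2\le N^3$.

Let $x$ lie in the same block as $z/m$, with $m\in\mathcal A$. By \eqref{top}, we may write $\alpha_0(x)=am/r+\vartheta$ with $\vartheta=m\xi+O(1/J)$. For $y\in V_x$,
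\[
\Big|\vartheta-\frac t{2\pi y}\Big|\ll\frac1J+\frac{M|\xi|}T\le\frac{\beta^{-O(1)}}J.
\]
Thus $e(\vartheta y)y^{-it}$ has variation at most $\beta^{-O(1)}$ on $V_x$. Such $x$ fill a set of measure $\gg\beta_1$, while $r$ and $t$ do not depend on $x$. By Lemma \ref{major} for all classes modulo $r$, and by partial summation, one of these $x$ satisfies
\[
\sum_{n\in V_x}g(n)e(\alpha_0(x)n)=1_{r\mid am}\int_{V_x}e(\vartheta y)\,dy+O\big(\beta^{-O(1)}JP^{-\eta_1}\big).
\]
If $r\mid am$, then $|\vartheta|\ge\|\alpha_0(x)\|$, and the integral is at most $\beta^2J$ in absolute value. For small $\eta$, this contradicts \eqref{large}.
\end{proof}

For an integer $E$, put $G_E(n)=g(n)g(E-n)-1$.

\begin{cor}\label{goldbach}
There is $\eta_3$ such that, for every real $\alpha$ and every interval $I$ with endpoints $O(J)$,
\[
\sum_{N<E\le2N}\Big|\sum_{n\in E/2+I}G_E(n)e(\alpha n)\Big|^2\ll NJ^2P^{-\eta_3}.
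\]
\end{cor}

\begin{proof}
With $n'=E-n$, we have $G_E(n)=(g(n)-1)g(n')+(g(n')-1)$. The condition $n-n'\in2I$ can be detected by an integral of the characters $e(\xi(n-n'))$ against a kernel of $L^1$-norm $O(\log P)$, independent of $E$.

Suppose that $E/2\in V_x$. Then $n$ and $n'$ lie in the union $V$ of the intervals $V_{x\exp(i/T)}$ with $i\in\Z$, $i=O(1)$. After the separation above, each of the two terms is a convolution of functions supported on $V$. By Parseval's identity, these $E$ contribute
\[
\ll JP^{o(1)}\sup_{\alpha'}\Big|\sum_{n\in V}(g(n)-1)e(\alpha'n)\Big|^2.
\]
Each $E$ occurs for a set of $x$ of measure $1/T$. Integrating over $x$ and using Theorem \ref{fourier}, we obtain $TJ^3P^{-\eta_2+o(1)}$, as required.
\end{proof}

\section{Asymptotic behavior in short intervals}\label{sec:asymp}

We keep the notation of Section \ref{sec:friable}, assume that $q,|h|\le P^{1/3}$, and put
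\[
H=P^2,\qquad X=NH,\qquad Y=JH=P^{12},\qquad K=J/H,\qquad A=P^5.
\]
Note that $X/Y=T$ and $J^2=YK$.

Fix one of the forms $Q$. Call a convex subsector of $\cD$ \emph{narrow} if any two of its vectors satisfy $\frac12\le B(v,v')/\sqrt{Q(v)Q(v')}\le2$. If $d$ is not a square, then $\cD$ is a disjoint union of $O(1)$ narrow sectors. If $d$ is a square, we cut $\cD$ according to the dyadic size of $\det(v,u_1)/\det(v,u_2)$. The resulting sectors are narrow, and only $O(\log X)$ of them contain a lattice point with $Q(v)\le4X$.

Let $\Omega$ be one of these sectors. When $d$ is a square, we impose in addition the conditions $\det(v,u_1)>A$ and $\det(v,u_2)>A$. In both cases $\Omega$ is convex and closed under addition.

\begin{prop}\label{pairs}
Put $w(\ell)=e(\theta\ell)\max(1-|\ell|/Y,0)$, where $\theta\in\R$. There is $\eta_4$ such that
\[
\sum_{\substack{v,v'\in\Omega\cap\Z^2\\X<Q(v),\,Q(v')\le4X}}\Phi(v)\overline{\Phi(v')}\,w\big(Q(v)-Q(v')\big)\ll XYP^{-\eta_4}.
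\]
\end{prop}

\begin{proof}
We group the pairs according to $z=v+v'$. Then $z\in\Omega$ and $Q(z)\asymp X$, so there are at most $X^{1+o(1)}$ values of $z$, by \eqref{reps}. For fixed $z$, the difference
\[
\ell(v)=Q(v)-Q(z-v)=B(z,2v-z)
\]
is an affine function of $v$. Let $\cC_z$ be the set of $v$ that occur with $|\ell(v)|\le Y$, and put
\[
\Psi(v)=\Phi(v)\overline{\Phi(z-v)}\,w(\ell(v)),\qquad\Sigma_z=\sum_{v\in\cC_z}\Psi(v).
\]
By \eqref{gram}, we have $\det(z,v)=\det(v',v)\ll X$. So, for a constant $C_0$, the set $\cC_z$ lies in the parallelogram
\[
\cR_z=\{v\in\R^2:|B(z,v-z/2)|\le Y,\ |\det(z,v)|\le C_0X\}.
\]
We shall use the coordinates $B(z,\cdot)$ and $\det(z,\cdot)$. They satisfy
\begin{equation}\label{jac}
Q(z)\det(u,u')=B(z,u)\det(z,u')-\det(z,u)B(z,u').
\end{equation}
In particular, $\cR_z$ has area $\asymp Y$.

\smallskip
\emph{A trivial bound.} The pairs with $\ell(v)=0$ number at most $X^{1+o(1)}$ in all. For the others, write $B(z,\cdot)=f\det(\cdot,u_0)$, with $u_0$ primitive and $f$ a positive integer. Then $\det(z,u_0)\asymp X/f$. Hence $\ell$ takes at most $2Y/f$ non-zero values on $\cC_z$, each at $O(f)$ points. So each $z$ accounts for $O(Y)$ pairs with $\ell(v)\ne0$. It therefore suffices to prove $\Sigma_z\ll YP^{-\eta}$ for all but $O(XP^{-\eta})$ values of $z$, with some $\eta=\eta(k)>0$.

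We shall discard values of $z$ by means of the following observation. If $a,b$ are integers of size $O(X)$ with $a^2\ne db^2$, then
\begin{equation}\label{divisor}
\#\{(z,u):u\in\Z^2,\ B(z,u)=a,\ \det(z,u)=b\}\ll X^{o(1)}.
\end{equation}
Indeed, $Q(z)$ divides $a^2-db^2$ by \eqref{gram}. So \eqref{reps} leaves $X^{o(1)}$ choices for $z$, and each of them determines $u$.

\smallskip
\emph{The directions.} Let $\lambda$ be the minimum of the norm $\max(T|B(z,u)|,|\det(z,u)|)$ over non-zero $u\in\Z^2$. Suppose that $\lambda\le TH^2$, and let $u$ attain the minimum. If $Q(u)=0$, then $d$ is a square and $|B(z,u)|=\sqrt d\,|\det(z,u)|>A>H^2$, which is impossible. So \eqref{divisor} applies, and the number of such $z$ is at most $TH^4X^{o(1)}=X^{1+o(1)}P^{-4}$. We discard them, and assume from now on that $\lambda>TH^2$.

A convex set of diameter $\rho$ for this norm contains $\mathrm{area}+O(1+\rho/\lambda)$ lattice points, because in a reduced basis it lies in a square of side $O(\rho/\lambda)$. Thus $\cR_z$ contains $O(Y)$ lattice points. Let $\cU_z$ be the set of primitive $u\in\Z^2$ with
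\[
|B(z,u)|\le J,\qquad N<\det(z,u)\le2N.
\]
Minkowski's theorem gives $\lambda\ll\sqrt{TX}=N/\sqrt K$, and we also have $N/\lambda<K/H$. By M\"obius inversion,
\[
|\cU_z|=\sum_{j\le2N/\lambda}\mu(j)\Big(\frac{2JN}{j^2Q(z)}+O\Big(\frac N{j\lambda}\Big)\Big)\asymp K.
\]
For $u\in\cU_z$, write $E(u)=\det(z,u)$. By \eqref{jac}, there is a constant $C_1$ such that
\begin{equation}\label{window}
|\det(v,u)-E(u)/2|\le C_1J,\qquad|\det(u,u')|\le C_1K
\end{equation}
for all $v\in\cR_z$ and $u,u'\in\cU_z$.

Put $R=\lfloor P^{\eta_3/8}\rfloor$ and cut $[-C_1J,C_1J]$ into $R$ equal intervals $I_1,\dots,I_R$. Call $E\in(N,2N]$ \emph{good} if
\begin{equation}\label{good}
\Big|\sum_{D\in E/2+I_i}G_E(D)\,e\Big(\frac{aD}r\Big)\Big|\le\frac J{R^2}\qquad(1\le i\le R,\ 1\le a\le r\le R).
\end{equation}
By Corollary \ref{goldbach}, the number of other $E$ is $\ll R^7NP^{-\eta_3}\le N/R$. By \eqref{divisor}, there are at most $X^{o(1)}JN/R=X^{1+o(1)}K/R$ pairs $(z,u)$ with $u\in\cU_z$ and $E(u)$ not good. After discarding $X^{1+o(1)}/R$ further values of $z$, we may assume that the set
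\[
\cU=\{u\in\cU_z:E(u)\text{ is good}\}
\]
has $\asymp K$ elements.

\begin{lem}\label{cover}
For such $z$,
\[
\sum_{v\in\cR_z\cap\Z^2}\Big(\sum_{u\in\cU}G_{E(u)}\big(\det(v,u)\big)\Big)^2\ll\frac{YK^2P^{o(1)}}R.
\]
\end{lem}

This lemma is proved at the end of the section. Together with Cauchy's inequality, it gives
\begin{equation}\label{decomp}
\begin{split}
\Sigma_z=\frac1{|\cU|}\sum_{u\in\cU}\ \sum_{|D-E(u)/2|\le C_1J}g(D)\,g(E(u)-D)\sum_{\substack{v\in\cC_z\\\det(v,u)=D}}\Psi(v)\\
+\,O\big(YP^{o(1)}R^{-1/2}\big).
\end{split}
\end{equation}

\smallskip
\emph{The sum along a line.} Fix $u$ and $D$ with non-zero weight, and write $E=E(u)$. By \eqref{shape},
\[
D=l\,p_1\cdots p_k,\qquad E-D=l'p_1'\cdots p_k',
\]
where $ql,ql'<P$. In the notation of Lemma \ref{line}, write $v=su-Du^*$. Then $z-v=(s_0-s)u-(E-D)u^*$ for a fixed integer $s_0$. The set $\cC_z$ is defined by $O(1)$ inequalities of degree at most $2$, and $\det(z,u)>N$. So $s$ runs over $O(1)$ intervals of length $O(H)$.

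By \eqref{gram}, we have $Q(u)\ll N^2/X$, and then $B(v,u),B(z-v,u)\ll N$. Lemma \ref{line} therefore applies to both $v$ and $z-v$ with error $O(|h|/X)$. We take $D_0=l$ and $D_0=l'$ respectively, and split the Kloosterman fractions by the Chinese remainder theorem. Up to this error,
\[
\Phi(v)\overline{\Phi(z-v)}=e\Big(\frac{a\bar s}{p_k}\Big)F_1(s)\cdots F_{2k+1}(s),\qquad p_k\nmid a.
\]
Here the $F_i$ are bounded by $1$ and have periods $ql,ql',p_1,\dots,p_{k-1},p_1',\dots,p_k'$. If $p_k\nmid E$, these periods are coprime to $p_k$. The factor $w(\ell(v))$ is a linear phase in $s$ times a function of bounded variation. Lemma \ref{vdc} and partial summation then bound the sum along the line by $O(HP^{-2^{-2k-2}})$.

The integer $E$ has $O(1)$ prime factors above $P$. So the case $p_k\mid E$ occurs for $O(J/P)$ values of $D$, and there we use the trivial bound $O(H)$. Since $JH=Y$, formula \eqref{decomp} gives
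\[
\Sigma_z\ll YP^{o(1)}\big(P^{-2^{-2k-2}}+R^{-1/2}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
Take $k\ge\max(20,13/\eps)$ and define $P$ by $X=P^{k+5/2}$, so that $P^{13}\le X^\eps$. We first treat $Y=P^{12}$, with $x\in[X,3X]$.

Insert \eqref{gauss} in the sum over $c$. On expanding the square, Proposition \ref{pairs} gives
\[
\int_X^{3X}\Big|\sum_{\substack{v\in\Omega\cap\Z^2\\x<Q(v)\le x+Y}}\Phi(v)e(\theta Q(v))\Big|^2dx\ll XY^2P^{-\eta_4}
\]
for each of the $O(\log X)$ regions $\Omega$. If $d$ is not a square, these regions account for all the terms.

Suppose now that $d$ is a square and $\theta=0$. There remain the lines $\det(v,u_i)=D$ with $i=1,2$ and $1\le D\le A$. No point with $Q(v)>X$ lies on two of them, because $A^2=o(X)$. On such a line $|B(v,u_i)|=\sqrt d\,D$, so the error in Lemma \ref{line} is $O(|h|/X)$. Moreover, $Q(v)$ is an affine function of $s$ with slope $\pm2\sqrt d\,D$. Let $\mathfrak m_{Q,i}(D)$ be the mean value of $\Phi_D$ over a period. The line then contributes
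\[
\frac{Y\,\mathfrak m_{Q,i}(D)}{2\sqrt d\,D}+O(qD).
\]
Take $D_0=(D,(qh)^\infty)$ in Lemma \ref{line}. The mean value then contains a Ramanujan sum equal to $\mu(D_1)$, so $|\mathfrak m_{Q,i}(D)|\le1/D_1$. For $Z\ge1$, this gives
\[
\sum_{D\ge Z}\frac{|\mathfrak m_{Q,i}(D)|}D\le Z^{-1/2}\sum_{D_0\mid(qh)^\infty}D_0^{-1/2}\sum_{D_1\ge1}D_1^{-3/2}\ll Z^{-1/2}(q|h|)^{o(1)}.
\]
Hence these lines contribute $\mathfrak cY+O(Y/P)$ in all, where
\begin{equation}\label{constant}
\mathfrak c=\frac1{2\sqrt d}\sum_Q\sum_{i=1}^2\sum_{D\ge1}\frac{\mathfrak m_{Q,i}(D)}D\ll(q|h|)^{o(1)}.
\end{equation}

This proves the estimate for the length $P^{12}$. An interval of any length between $P^{13}$ and $X$ is a union of intervals of length $P^{12}$ and of a remainder contributing $O(P^{12}X^{o(1)})$. The general case follows from the triangle inequality in $L^2$.
\end{proof}

In the next three proofs, $Y$ again denotes any length in $[X^\eps,X]$.

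\begin{proof}[Proof of Theorem \ref{main}]
Write an odd $c$ as $c_0c_1$, with $c_0=(c,n^\infty)$. The Chinese remainder theorem gives
\[
K_2(m,n;c)=K_2(m\bar c_1,n\bar c_1;c_0)\,K_2(m\bar c_0,n\bar c_0;c_1).
\]
By \eqref{salie} and the reciprocity $\bar c_0/c_1+\bar c_1/c_0\equiv1/(c_0c_1)\pmod1$, the second factor is
\[
\epsilon_{c_1}\sqrt{c_1}\,\Big(\frac{nc_0}{c_1}\Big)\sum_{\nu^2\equiv mn\ (\mathrm{mod}\ c_1)}e\Big(-\frac{2\nu\bar c_1}{c_0}\Big)e\Big(\frac{2\nu}{c_0c_1}\Big).
\]
Let $L$ be a period of $\psi$. For fixed $c_0$, the function $c_1\mapsto1_{(c_1,2n)=1}\cK(c_0c_1)$ is therefore a constant of size $O(\tau(c_0))$ times a sum $W(c_1)$, with
\[
d=mn,\qquad q=4|n|Lc_0,\qquad h=8|n|L.
\]
Let $\mathfrak c(c_0)\ll c_0^{o(1)}$ be the resulting mean value, and put $C=\sum\mathfrak c(c_0)/c_0$, summed over odd $c_0\mid n^\infty$.

Let $\delta\le\min(\eps,1)$ be admissible in Theorem \ref{weyl} for $\eps/2$. For each $c_0\le X^{\delta/3}$, we apply that theorem with $X/c_0$, $Y/c_0$ and $c_0\theta$. There are only $X^{o(1)}$ possible values $c_0\le3X$. So the larger $c_0$ contribute $O(YX^{-\delta/3+o(1)})$, both to the sum and to $CY$. The triangle inequality in $L^2$ completes the proof.
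\end{proof}

\begin{proof}[Proof of Corollary \ref{chowla}]
We argue as in \cite{MRT1}. We may assume $\eps<1/2$. By splitting the range of $\ell$ and translating $b$, we may also assume that $Y\le X^{1/2}$ and that $b$ is supported on $[1,3X]$. Put
\[
S_1(\theta)=\sum_{X<c\le2X}\cK(c)e(\theta c),\qquad S_2(\theta)=\sum_cb(c)e(-\theta c).
\]
Gallagher's lemma \cite[Lemma 1]{Ga} and Theorem \ref{main} give, for every $\theta$,
\begin{align*}
\int_{|\theta'-\theta|\le1/(2Y)}|S_1(\theta')|^2d\theta'&\ll\frac1{Y^2}\int_\R\Big|\sum_{\substack{x<c\le x+Y\\X<c\le2X}}\cK(c)e(\theta c)\Big|^2dx\\
&\ll X^{1-\delta}+X^{1/2+o(1)}.
\end{align*}
The inner sum in the corollary is $\int_0^1S_1(\theta)S_2(\theta)e(\ell\theta)\,d\theta$. Majorize $1_{[1,Y]}$ by a non-negative function whose Fourier transform is $O(Y)$ and is supported in $[-1/(2Y),1/(2Y)]$. The sum over $\ell$ of the squared absolute values is then
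\[
\ll Y\int_0^1|S_2(\theta)|^2\int_{|\theta'-\theta|\le1/(2Y)}|S_1(\theta')|^2\,d\theta'\,d\theta\ll YX\big(X^{1-\delta}+X^{1/2+o(1)}\big).
\]
Cauchy's inequality gives the first assertion, with a smaller $\delta$. For the second, fix the differences $\ell_i-\ell_1$ and let $b$ be the product of the last $r$ factors, divided by a bound of size $X^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equi}]
Take $q=1$ and $\omega=1$. The Erd\H os--Tur\'an inequality bounds the error, uniformly in $I$, by a constant times
\[
YX^{-\delta+o(1)}+\sum_{1\le h\le X^\delta}\frac1h\Big|\sum_{x<c\le x+Y}W(c)\Big|.
\]
By Theorem \ref{weyl}, the average of this over $x$ is $\ll YX^{-\delta/2+o(1)}$. Markov's inequality gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
We expand the square. The terms with $u=u'$ give $O(YKP^{o(1)})$, which is acceptable.

Let $u\ne u'$ and put $\Delta=\det(u,u')$. Two vectors $u'$ with the same $\Delta$ differ by an integer multiple of $u$. Since $\det(z,\cdot)\in(N,2N]$ on $\cU$, the pair $(u,\Delta)$ determines $u'$. In particular $\Delta\ne0$, and $|\Delta|\le C_1K$ by \eqref{window}.

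Write $u'=\kappa u+\Delta u^*$ with $\det(u,u^*)=1$. Then $(\kappa,\Delta)=1$, because $u'$ is primitive. The map $v\mapsto(\det(v,u),\det(v,u'))$ is a bijection from $\Z^2$ onto the lattice
\[
\{(D,D')\in\Z^2:D'\equiv\kappa D\pmod\Delta\}.
\]
By \eqref{window}, the image of $\cR_z$ is a convex set covered by the $R^2$ boxes
\[
(E(u)/2+I_i)\times(E(u')/2+I_{i'}).
\]

The boundary of this image meets $O(R)$ boxes. As $|\Delta|\ll J/R$, each box contains $O(J^2R^{-2}|\Delta|^{-1})$ points of the lattice. Summed over $u$ and $\Delta$, these boxes contribute $O(KJ^2P^{o(1)}/R)$.

For the other boxes, put
\[
\mathcal V_{u,i}(\Delta)=\sum_{b\ (\mathrm{mod}\ \Delta)}\Big(\sum_{\substack{D\in E(u)/2+I_i\\D\equiv b\ (\mathrm{mod}\ \Delta)}}G_{E(u)}(D)\Big)^2.
\]
Since $\kappa$ is invertible modulo $\Delta$, a box contained in the image contributes at most $\mathcal V_{u,i}(\Delta)+\mathcal V_{u',i'}(\Delta)$. Together, these boxes contribute
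\begin{equation}\label{interior}
\ll R\sum_{u\in\cU}\ \sum_{i\le R}\ \sum_{1\le\Delta\le C_1K}\mathcal V_{u,i}(\Delta).
\end{equation}
Let $\widehat G(a/r)$ be the sum on the left of \eqref{good}, with $E=E(u)$. By orthogonality of additive characters,
\[
\sum_{1\le\Delta\le C_1K}\mathcal V_{u,i}(\Delta)\ll\log P\sum_{r\le C_1K}\frac1r\sum_{\substack{a\ (\mathrm{mod}\ r)\\(a,r)=1}}|\widehat G(a/r)|^2.
\]
In the last double sum, the terms with $r\le R$ give at most $J^2/R^3$, by \eqref{good}. For $r>R$ we apply the large sieve \cite[Theorem 7.11]{IK} in dyadic ranges. It gives
\[
\ll P^{o(1)}\Big(\frac J{R^2}+K\Big)\frac JR\ll\frac{J^2P^{o(1)}}{R^3},
\]
because $K=J/H\le J/R^2$. So \eqref{interior} is $O(KJ^2P^{o(1)}/R)$ as well. The lemma follows from $J^2=YK$.
\end{proof}

\section{Examples}\label{sec:ex}

In \cite{Lo}, the bias comes from theta series of weight $1/2$. In \eqref{constant}, it comes from the lattice lines next to the two isotropic directions of $Q$. We compare the two descriptions when $m=n=1$ and $\psi$ is the indicator function of the odd multiples of an odd integer $L$.

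For such a multiple $c$, formula \eqref{salie} gives
\[
\cK(c)=\sum_{ab=c,\ (a,b)=1}e\Big(\frac{4\bar a}b-\frac2c\Big).
\]
The lines in question are those on which $a$ or $b$ is fixed, and the two families contribute equally. Fix an odd $b$ and put $L_b=L/(L,b)$. Then $a$ runs over the odd multiples of $L_b$, so the line is empty unless $(L_b,b)=1$. In that case it contributes $\mu(b)/(2L_bb^2)$ to the mean value. Hence
\[
C=\sum_{\substack{b\ \mathrm{odd}\\(L_b,b)=1}}\frac{\mu(b)}{L_bb^2}=\frac8{\pi^2L}\prod_{p\,\|\,L}\Big(1+\frac1p\Big)^{-1}\prod_{p^2\mid L}\Big(1-\frac1{p^2}\Big)^{-1}.
\]
This gives the following values.
\begin{itemize}
\item[-] Example 1: for $L=1$, we get $C=8/\pi^2$.
\item[-] Example 2: for $L=27$, we get $C=1/(3\pi^2)$.
\item[-] Example 3: for $L=45$, we get $C=1/(6\pi^2)$.
\end{itemize}
They agree with the values in \cite[Section 5]{Lo}, where they are tested numerically on long sums. By Theorem \ref{main}, they are also the asymptotic averages of $\cK$ over almost all intervals $(x,x+X^\eps]$ with $X\le x\le2X$.

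\end{document}
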